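\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\st}{\lambda_{\mathrm{st}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{pbm}[thm]{Problem}
\newtheorem*{rem}{Remark}

\title[Liouville domains with handles of index $2n-2$]
{Liouville domains with handles of index $2n-2$ and the failure of the
Thurston-Bennequin inequality in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact almost complex manifold of dimension $2n\ge 6$
without handles of index greater than $2n-2$ is a Liouville domain.
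The proof combines
i) handles attached along thin neighborhoods of contact submanifolds,
ii) Liouville structures on products with surfaces of high genus,
iii) a Liouville domain whose fundamental group is carried by thin parts and
iv) surgery on these parts.
It follows that a compact simply connected manifold of dimension at least six
with connected boundary is a Liouville domain exactly when it is almost complex.
We also determine which closed simply connected manifolds of these dimensions
are connected summands of closed symplectic manifolds.
\end{abstract}

\maketitle

\section{Introduction}
In dimension $2n\ge 6$, the Weinstein domains are topologically the almost
complex manifolds built from handles of index at most $n$
(Eliashberg \cite{EStein}). A Liouville domain may need handles of higher
index, as McDuff's answer \cite{McDuff} to Calabi's question shows.
The examples in the literature come from special families
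\cite{Geiges, Mitsumatsu, MNW, Huang}, and from operations such as products,
handle attachments and passage to Donaldson submanifolds \cite{BCS, ACS}.
The $h$-principle of Eliashberg and Murphy \cite{EM} allows arbitrary handles,
but it requires an overtwisted concave end and so never yields a domain.
We prove the following existence $h$-principle.

\begin{thm}\label{main}
Let $(W,J)$ be a compact almost complex cobordism of dimension $2n\ge 6$.
Suppose that $J$ induces a contact structure $\xi$ on the possibly empty end
$\partial_-W$, and that $W$ is built on $\partial_-W$ from handles of index at
most $2n-2$. Then $W$ has the structure of a Liouville cobordism with concave
end $(\partial_-W,\xi)$, whose almost complex structure is homotopic to $J$
relative to $\partial_-W$.
\end{thm}

For connected $W$, the condition on the handles means that $\partial_+W$ is
non-empty and connected and that $\pi_1(\partial_+W)\to\pi_1(W)$ is onto
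(Theorem \ref{Wall}). The theorem is false for $n=2$, where a handle of index
$2n-2$ is subject to the Thurston-Bennequin inequality. Higher dimensional
forms of this inequality were sought by Mori \cite{Mori}. Theorem \ref{main}
says that handles of codimension two obey no such constraint.
We do not treat handles of index $2n-1$. The proof has four parts.
\begin{enumerate}
\item[i)] In \S2, we realize handles of index at most $2n-3$ as products of
Eliashberg-Murphy cobordisms with a small disk.
\item[ii)] In \S3, we construct Liouville forms on products of a disk with
closed surfaces. Poisson brackets take the place of the area of the surfaces.
\item[iii)] In \S4, we obtain from these a parallelizable Liouville domain
$F^{2n-2}\times D^2$. It is a standard product with a very small disk over a
large ball in $F$, and also over neighborhoods of loops generating $\pi_1(F)$.
\item[iv)] In \S5, we kill these loops by surgery and remove the ball.
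What remains can be attached along any sphere of codimension two. It differs
from a single handle of index $2n-2$ only by handles of the kind treated in i).
\end{enumerate}
In \S6, we apply the theorem to disk bundles and to closed symplectic
manifolds, and we list some problems.

\section{Handles attached along thin tubes}
Throughout, $n=m+1\ge 3$. On $\C^k$ we put $\rho=|z|^2/2$,
$\st=\frac12\sum(x_jdy_j-y_jdx_j)$ and $B^{2k}(a)=\{\rho\le a\}$.
We write $D(a)=B^2(a)$, on which $\st=\rho\,d\varphi$.
Contact structures are cooriented. A cooriented hypersurface in an almost
complex manifold inherits an almost contact structure.

\begin{defn}
A $1$-form $\lambda$ is a Liouville form if $d\lambda$ is symplectic. Its
Liouville field $Z$ is defined by $\iota_Zd\lambda=\lambda$.
A Liouville handle is a compact manifold $H$ with corners, equipped with a
Liouville form, whose boundary is divided into $\partial_-H$ and $\partial_+H$
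so that $Z$ points inwards along $\partial_-H$ and outwards along every face of
$\partial_+H$. It is a Liouville cobordism if these two parts are disjoint
closed manifolds, and a Liouville domain if moreover $\partial_-H=\emptyset$.
\end{defn}

Since $\iota_Z(d\lambda)^n=n\lambda\wedge(d\lambda)^{n-1}$, the field $Z$ is
positively transverse to a cooriented hypersurface if and only if $\lambda$
restricts to a positive contact form on it. We quote three results.

\begin{thm}[\cite{EOT, BEM}; {\cite[Theorem 1.1]{EM}}]\label{EMthm}
1) Every almost contact structure on a closed manifold is homotopic to an
overtwisted contact structure.

2) Let $C$ be a connected almost complex cobordism of dimension at least four
between non-empty overtwisted contact manifolds. Then $C$ is a Liouville
cobordism between them, in the given homotopy class relative to the boundary.
\end{thm}

\begin{thm}[Casals-Pancholi-Presas \cite{CPP}]\label{CPPthm}
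Let $(N^{2n-3},\ker\alpha)$ be a closed connected contact manifold and
$j:N\times D(1)\to (M^{2n-1},\xi)$ an embedding into a contact manifold.
Suppose given a homotopy of almost contact structures from $j^*\xi$ to
$\ker(\alpha+\st)$. Then, for all small $\delta>0$, the restriction of $j$ to
$N\times D(\delta)$ is isotopic to a contact embedding, and the given homotopy
deforms along the isotopy to the constant one.
\end{thm}

Indeed, the homotopy makes $j|N$ a formal isocontact embedding with
trivialized normal bundle. Theorem 2 of \cite{CPP} deforms it through such
embeddings to a genuine one, and the neighborhood theorem for contact
submanifolds provides $\delta$.

\begin{thm}[Wall \cite{Wall}]\label{Wall}
Let $W$ be a compact connected cobordism of dimension $d\ge 6$. If
$(W,\partial_+W)$ is $r$-connected and $r\le d-4$, then $W$ is built on
$\partial_-W$ from handles of index at most $d-r-1$.
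\end{thm}

The next lemma is the usual concatenation (see \cite[\S2]{EM}).

\begin{lem}\label{glue}
Let $X$ be a Liouville cobordism, $H$ a Liouville handle and
$j:\partial_-H\to\partial_+X$ a contact embedding. Then $X\cup_jH$ is a
Liouville cobordism with the same concave end as $X$.
\end{lem}

\begin{proof}
Multiply the form of $H$ by a large constant, and enlarge $X$ by a piece of the
symplectization of $\partial_+X$ so that $j$ preserves the contact forms.
Glue along the Liouville flow. The Liouville field points outwards along every
face of the new convex end, so the corners can be rounded transversely to it.
\end{proof}

If $j$ comes from Theorem \ref{CPPthm}, the almost complex structure of
$X\cup_jH$ is the one obtained by gluing along the original embedding by means
of the given homotopy.

It suffices to prove Theorem \ref{main} for $W=(M\times[0,1])\cup h$, where $M$
is a contact manifold and $h$ is a single handle. Indeed, after realizing some
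of the handles we extend the homotopy of $J$ over the others and continue from
the new convex end.

\begin{prop}\label{low}
Theorem \ref{main} holds if all the handles have index at most $2n-3$.
\end{prop}

\begin{proof}
Let $h$ have index $k$. For $k\le 1$ we use a Weinstein handle, since
$SO(2n)/U(n)$ is connected and simply connected. Let $2\le k\le 2n-3$.
In the attaching region $S^{k-1}\times D^{2n-k}$ take
$$N=S^{k-1}\times S^{2n-2-k},$$
where the second factor is an unknotted sphere of codimension two through the
center of $D^{2n-k}$. It has a tubular neighborhood $N\times D^2$. Let $C$ be
obtained from $N\times[0,1]$ by attaching a $k$-handle along
$S^{k-1}\times\{\mathrm{pt}\}$ with the product framing. Then $W$ is obtained
from $M\times[0,1]$ by attaching $C\times D^2$ along $N\times D^2$. The
cobordism $C$ is connected, and $\partial_+C\ne\emptyset$.

The inclusion $SO(2n-2)/U(n-1)\to SO(2n)/U(n)$ is $(2n-3)$-connected, and $C$
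has the homotopy type of a complex of dimension $2n-3$. Hence $J$ is homotopic
on $C\times D^2$ to a product $J_C\oplus i$. By Theorem \ref{EMthm}, $J_C$ is
homotopic to the structure of a Liouville cobordism $(C,\lambda_C)$ with
overtwisted ends. Put $\alpha=\lambda_C|N$. For every $\delta>0$, the product
$(C\times D(\delta),\lambda_C+\st)$ is a Liouville handle whose negative
boundary is $(N\times D(\delta),\alpha+\st)$. We choose $\delta$ by
Theorem \ref{CPPthm} and apply Lemma \ref{glue}.
\end{proof}

\begin{rem}
The smallness of $\delta$ is essential, because a large neighborhood of an
overtwisted submanifold is overtwisted \cite{CMP}. That multiplication by a
disk makes Liouville structures flexible is also the theme of
Eliashberg-Ogawa-Yoshiyasu \cite{EOY}. The proof breaks down for $k=2n-2$.
There $C$ would be an exact symplectic manifold with only a concave end, which
Stokes' theorem forbids.
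\end{rem}

\section{Products with surfaces}
We begin with an elementary extension lemma.

\begin{lem}\label{stokes}
Let $Q$ be a compact connected oriented surface and $\beta$ a germ of a
$1$-form along $\partial Q$ with $d\beta>0$ and $\int_{\partial Q}\beta>0$.
Then $\beta$ extends to $Q$ with $d\beta>0$.
\end{lem}

\begin{proof}
Extend $d\beta$ to a positive form $\sigma$ of total area
$\int_{\partial Q}\beta$, and extend $\beta$ arbitrarily. Then $\sigma-d\beta$
has a primitive supported in $\Int Q$, which we add to $\beta$.
\end{proof}

Fix a disk $Y\subset\R^2$ containing the segment $I=[-1,1]\times\{0\}$, and
disjoint small round disks $D_\pm\subset\Int Y$ centered at $(\pm1,0)$.
By Lemma \ref{stokes}, there is a form $\lambda_0$ which makes $Y$ a Liouville
domain and each $D_\pm$ a copy of $(D(1),\st)$. Coorient the three circles
$\Gamma=\partial Y\cup\partial D_+\cup\partial D_-$ outwards.

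\begin{defn}
Let $S_1,\dots,S_l$ be compact oriented surfaces, with points denoted by $z_j$.
A $1$-form $\lambda$ on $Y\times S_1\times\dots\times S_l$ is admissible if
\begin{enumerate}
\item[i)] $d\lambda$ is a positive symplectic form on every slice
$Y\times S_1\times\dots\times S_i\times\{\mathrm{pt}\}$, $0\le i\le l$, and
\item[ii)] its Liouville field is positively transverse to
$\Gamma\times S_1\times\dots\times S_l$.
\end{enumerate}
Let $\beta$ be a $1$-form with $d\beta>0$ on a region $\Delta\subset S_j$.
We say that $\lambda$ splits over $(\Delta,\beta)$ if, on $\{z_j\in\Delta\}$,
it is the sum of $\beta$ and a form pulled back from the product of the other
factors.
\end{defn}

Where $\lambda$ splits, its Liouville field is the sum of those of the two
summands. Thus $\lambda$ is admissible there if and only if the second summand
is admissible.

\begin{prop}\label{product}
There are closed connected oriented surfaces $\Sigma_1,\dots,\Sigma_m$, disks
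$D_i=D(\e_i)\subset\Sigma_i$ and an admissible form $\lambda$ on
$Y\times\Sigma_1\times\dots\times\Sigma_m$ with the following properties.
\begin{enumerate}
\item[i)] $\lambda$ splits over a neighborhood of each $(D_i,\st)$.
\item[ii)] On the slice $Y\times\Sigma_i=\{z_j=0\ (j\ne i)\}$ we have
$\lambda=\lambda_0+A_i$, where $A_i$ is a family of $1$-forms on $\Sigma_i$
parametrized by $Y$.
\item[iii)] Each $K_i=\Sigma_i\setminus\Int D_i$ has a form $\gamma_i$ which
makes it a Liouville domain and satisfies
$|\gamma_i\wedge\partial_\varphi A_i|\le\frac12d\gamma_i$ on
$\partial D_+\times K_i$. Here $\varphi$ is the angle on $\partial D_+$.
\end{enumerate}
\end{prop}

We add the factors one at a time. Suppose that $\lambda$ is admissible on
$X=Y\times\Sigma_1\times\dots\times\Sigma_l$ and splits over the disks
$D_1,\dots,D_l$. Put $e=l+1$, $\omega=d\lambda$ and
$\Gamma_X=\Gamma\times\Sigma_1\times\dots\times\Sigma_l$. For a $2$-form $\nu$
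and functions $a,b$ on $X$, define
$$e\,\nu\wedge\omega^{e-1}=(\tr\nu)\,\omega^e,\qquad \{a,b\}=\tr(db\wedge da).$$
We call a function \emph{basic} if, for every $j$, it is independent of $z_j$
near $\{z_j=0\}$. We say that it has degree $d$ if $Za=d\cdot a$ near
$\Gamma_X$. The bracket of two basic functions of degree one is again basic of
degree one.

\begin{lem}\label{bracket}
There are basic functions $a_1,b_1,\dots,a_g,b_g$ of degree one such that
$\sum_k\{a_k,b_k\}>0$ on $X$.
\end{lem}

\begin{proof}
On a collar of $\Gamma_X$ define $r$ by $r|\Gamma_X=1$ and $Zr=r$. It is basic,
since the flow is a product near $\{z_j=0\}$. Take a positive function $f$ which
is locally constant outside the collar, is a non-decreasing function of $r$ on
each component of the collar, and is a constant multiple of $r$ near each
component of $\Gamma_X$. Then $f$ is basic of degree one and $Zf\ge0$.

Let $\chi\ge0$ be a non-increasing function on $[0,\infty)$, equal to $1$ near
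$0$ and with small support. Write $\beta_j=\rho_jd\varphi_j$ for the standard
form on $D_j$, and put
$$\mu=f\Bigl(\lambda-\sum_{j=1}^l\chi(\rho_j/f)\,\beta_j\Bigr).$$
Then $\mathcal{L}_Z\mu=2\mu$ near $\Gamma_X$. Near $\{z_j=0\}$ the form $\mu$
is pulled back from the other factors. Since $\lambda$ splits and $f$ is
independent of $z_j$ on the support of $\chi(\rho_j/f)$, we have
$$\tr d(f\lambda)=ef+Zf,\qquad
\tr d\bigl(f\chi(\rho_j/f)\beta_j\bigr)
=\frac{\partial}{\partial\rho_j}\bigl(\rho_jf\chi(\rho_j/f)\bigr)\le f.$$
Hence $\tr d\mu\ge(e-l)f>0$. It remains to write $\mu=\sum_kb_k\,da_k$ with
$a_k,b_k$ basic of degree one, for then $\sum_k\{a_k,b_k\}=\tr d\mu$.

Let $x\in X$, and let $X'$ be the slice on which those $z_j$ vanish that vanish
at $x$. Near $x$, the form $\mu$ is pulled back from $X'$. So
$\mu=\sum w_kdu_k$ for local coordinates $u_k$ of $X'$. If $x\in\Gamma_X$, we
take $u_k$ of degree one, namely $r$ and the products of $r$ with $Z$-invariant
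coordinates. Then the $w_k$ have degree one too.
There are basic bump functions of degree zero with arbitrarily small support
around $x$. To get one, multiply a bump function of degree zero on $X'$ by
factors $\chi(c\rho_j/f)$ with $c$ large. Take a finite partition of unity
$\{\psi\}$ made from them, and basic cut-off functions $\psi'$ of degree zero
equal to $1$ on the support of $\psi$. Then
$\mu=\sum_\psi\sum_k(\psi w_k)\,d(\psi'u_k)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
Let $\Sigma$ be an oriented surface and $A$ a family of $1$-forms on $\Sigma$
parametrized by $X$, locally $A=a\,du+b\,dv$. Expanding the power gives
\begin{equation}\label{curv}
\bigl(d(\lambda+A)\bigr)^{e+1}=(e+1)\,\omega^e\wedge\Omega_A,\qquad
\Omega_A=(\partial_ub-\partial_va+\{a,b\})\,du\wedge dv.
\end{equation}
Take the functions of Lemma \ref{bracket}, put $\kappa=\sum\{a_k,b_k\}$, and let
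$\Sigma$ be closed of genus $g$. Choose disks $D\subset\Int D'\subset\Sigma$,
and $g$ disjoint punctured tori outside $D'$. In the $k$-th one take compactly
supported closed forms $\theta_k,\theta_k'$ with
$\int\theta_k\wedge\theta_k'=1$. Let $\sigma\ge0$ be a $2$-form of integral $1$
which vanishes on $D$ and is positive outside $\Int D'$. Choose $\eta_k$
vanishing on $D$ with $d\eta_k=\sigma-\theta_k\wedge\theta_k'$. Let $\beta$ be
a $1$-form on $\Sigma$ which is standard on $D$ and has $d\beta>0$ on $D'$.
After multiplying $\beta$ by a small constant, we have $\kappa\sigma+d\beta>0$
on $X\times\Sigma$. Put
$$A=\e\sum_k(a_k\theta_k+b_k\theta_k')
+\e^2\Bigl(\sum_k\{a_k,b_k\}\eta_k+\beta\Bigr).$$
The forms $\theta_k,\theta_k'$ are closed, and their supports are disjoint for
different $k$. Therefore
$$\Omega_A=\e^2(\kappa\sigma+d\beta)+O(\e^3),$$
which is positive for small $\e$. So $d(\lambda+A)$ is a positive symplectic
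form. Its restriction to each $X\times\{\mathrm{pt}\}$ is $\omega$.

Near $\Gamma_X$, let $\widehat A$ be obtained from $A$ by replacing $\beta$ with
$r\beta$. Its coefficients have degree one, so
$\iota_Zd(\lambda+\widehat A)=\lambda+\widehat A$. Along $\Gamma_X$, the form
$\Omega_{\widehat A}$ has the same expansion as $\Omega_A$ and is positive.
Thus $\lambda+\widehat A$ is a Liouville form near $\Gamma_X\times\Sigma$ with
Liouville field $Z$, and it restricts to a positive contact form on this
hypersurface. The form $\lambda+A$ has the same restriction, so it is
admissible.

As the coefficients of $A$ are basic, $\lambda+A$ splits over smaller disks
around the centers of $D_1,\dots,D_l$. It also splits over $(D,\e^2\beta)$.
Starting from $X=Y$ and repeating this $m$ times, we get i) and ii).
For iii), choose before $\e$ a Liouville form $\gamma$ on $\Sigma$ minus the
center of $D$, whose Liouville field points radially towards that center in
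$D$. The derivative $\partial_\varphi A$ vanishes over $D$ and is $O(\e)$
elsewhere. Hence iii) holds for small $\e$, and it persists when the disks are
shrunk at later steps.
\end{proof}

\begin{rem}
Formula (\ref{curv}) says that we need a fat connection in the sense of
Weinstein \cite{Weinstein}; see Lerman \cite{Lerman} for the contact version.
Positive curvature produced by commutators appears in Giroux's work
\cite{Giroux} on circle bundles, and in Bourgeois' contact structures
\cite{Bourgeois} on $M\times T^2$.
\end{rem}

\section{A Liouville domain with many thin parts}
Fix the data of Proposition \ref{product} once and for all. We use the
following Liouville domains of dimension $2m$ as models:
$$E_0=(B^{2m}(1),\st),\qquad
E_i=(K_i\times B^{2m-2}(1),\gamma_i+\st)\quad(1\le i\le m),$$
where the corners of $E_i$ are rounded from the inside. Denote their forms by
$\lambda_{E_i}$.

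Let $S_i$ be a surface obtained from a disk by replacing finitely many small
disks with copies of $K_i$, which we call \emph{blocks}. Choose a collar $T_i$
of $\partial S_i$ disjoint from the blocks, and put
$$\Pi=S_1\times\dots\times S_m,\qquad T=\bigcup_i\{z_i\in T_i\}\subset\Pi,$$
$$G=\bigl((D_+\cup D_-)\times\Pi\bigr)\cup(Y\times T)\subset Y\times\Pi.$$
Let $U=I\times\Pi'$, where $\Pi'\subset\Pi$ is the product of the surfaces
bounded by the middle circles of the $T_i$. After rounding corners, $G$ is a
tubular neighborhood $F\times D^2$ of $F=\partial U$ in $Y\times\Pi$.
The two normal directions are the outer normal of $U$ and the second
coordinate direction of $Y$. Over $\Pi\setminus T$, this product structure can
be taken to agree with that of $D_+\times\Pi$.

\begin{prop}\label{thin}
For every sufficiently large $R$, we can choose the surfaces $S_i$ and a form
which makes $G$ a Liouville domain, so that the following hold.
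\begin{enumerate}
\item[i)] $\Pi\setminus T$ contains pairwise disjoint copies of the models.
There is one copy of $E_0$, and for each block $K_i\subset S_i$ there is one
copy of $E_i$, lying in the product of that block with a ball in the other
factors. For each of these copies $E$, the form on $D_+\times E$ is
$\st+R\lambda_E$.
\item[ii)] There is a framing of $Y\times\Pi$ whose restriction to $G$ is a
trivialization of $TG$ as a complex vector bundle.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the constants.}
For a family $A$ of $1$-forms on a surface parametrized by $D_+$, the form
$\st+A$ restricts on the boundary to $\alpha=d\varphi+A$. We have
$$\alpha\wedge d\alpha=d\varphi\wedge c(A),\qquad
c(A)=dA-A\wedge\partial_\varphi A,$$
where $dA$ is the differential along the surface. Admissibility gives
$\Omega_{A_i}>0$ and $c(A_i)>0$. On $D_+\times K_i$ put
$A_i^s=(1-s)A_i+sR\gamma_i$ for $s\in[0,1]$. Then
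\begin{align*}
\Omega_{A_i^s}&=(1-s)^2\Omega_{A_i}+s\bigl\{(1-s)dA_i+R\,d\gamma_i\bigr\},\\
c(A_i^s)&=(1-s)^2c(A_i)+s\bigl\{(1-s)dA_i
+R\bigl(d\gamma_i-(1-s)\gamma_i\wedge\partial_\varphi A_i\bigr)\bigr\}.
\end{align*}
By Proposition \ref{product} iii), both are positive for all $s$ once $R$ is
large. Fix such an $R$. Choose $\varsigma>0$ such that the forms
$\alpha_s=d\varphi+A_i^s$ satisfy
\begin{equation}\label{slow}
\varsigma\,|\partial_s\alpha_s\wedge d\alpha_s|<\alpha_s\wedge d\alpha_s
\quad\text{on }\partial D_+\times K_i,\text{ for all }s\text{ and }i.
\end{equation}
Since $\int d\rho/\rho$ diverges, there are $a>R$ and a function
$s:[0,a]\to[0,1]$ with $s=1$ on $[0,R]$, $s=0$ near $a$, and
$|\rho s'(\rho)|\le\varsigma$. Put $v_i=\int_{K_i}d\gamma_i$. Choose an integer
$L$ with $2\pi\e_i(L-1)>Rv_i$ for all $i$, and then an integer $k$ with
\begin{equation}\label{area}
k\bigl(2\pi\e_i(L-1)-Rv_i\bigr)>2\pi\bigl((L+1)a+1\bigr)\quad\text{for all }i.
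\end{equation}

\emph{Step 2: the surfaces.}
Let $S_i$ have $kL$ blocks, divided into classes $1,\dots,L$ of $k$ blocks each.
Let $Q_i$ be the planar surface complementary to the blocks. In $Q_i$ we take
the collar $T_i=S^1\times[-1,1]$ with the form $p\,dq$, and disks
$\Delta_i^0,\dots,\Delta_i^L$, each a copy of $(D(a),\st)$. All of these are
disjoint from each other and from the blocks.

For $0\le\nu\le L$ there is a form $\beta_i^\nu$ on $Q_i$ with
$d\beta_i^\nu>0$, which extends the forms given near $T_i$ and near the disks,
and which satisfies the following condition. Along the boundary of a block of
class $\nu$ it continues $R\gamma_i$, and along the boundary of any other block
it continues $A_i$, which equals $\st$ there. No block has class $0$.
To see this, apply Lemma \ref{stokes} to the complement in $Q_i$ of $T_i$ and
the disks. A block contributes $-Rv_i$ or $2\pi\e_i$ to the boundary integral,
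each disk contributes $-2\pi a$, and $T_i$ contributes $-2\pi$. The sum is
positive by (\ref{area}).

\emph{Step 3: the domain.}
For $\mathcal J\subset\{1,\dots,m\}$, let $\lambda_{\mathcal J}$ be the
restriction of the form of Proposition \ref{product} to
$\{z_j=0\ (j\in\mathcal J)\}$. On the part of $Y\times\Pi$ where $z_j\in Q_j$
for $j\in\mathcal J$ and $z_j$ lies in a block for $j\notin\mathcal J$, put
$$\Lambda=\lambda_{\mathcal J}+\sum_{j\in\mathcal J}\beta_j^0.$$
By the splitting property these forms fit together to an admissible form on
$Y\times\Pi$, which splits over each $(Q_j,\beta_j^0)$.
Its Liouville field is positively transverse to $\Gamma\times\Pi$, and it points
out of $\{z_j\in T_j\}$ along both ends, because its $T_j$-component is
$p\partial_p$. So it points outwards along every face of $G$.

The slices in the definition of admissibility give a flag of symplectic
subbundles of $T(Y\times\Pi)$. The successive quotients are pulled back from
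$Y,S_1,\dots,S_m$, which are surfaces with boundary. Hence $T(Y\times\Pi)$ is
trivial as a complex vector bundle, and ii) holds for $\Lambda$.

\emph{Step 4: the deformation.}
For $1\le i\le m$ and $1\le\nu\le L$, let $B_{i,\nu}$ be the ball
$B^{2m-2}(a)\subset\prod_{j\ne i}\Delta_j^\nu$. On
$D_+\times S_i\times B_{i,\nu}$ we have $\Lambda=\st+\mathcal A^0+\st$. Here
$\mathcal A^0$ equals $A_i$ on the blocks and $\beta_i^0$ on $Q_i$.
Let $\mathcal A^\nu$ equal $R\gamma_i$ on the blocks of class $\nu$, $A_i$ on
the other blocks, and $\beta_i^\nu$ on $Q_i$. We replace $\Lambda$ there by
$$\Lambda'=\st+\mathcal A_{s(\rho)}+\st,\qquad
\mathcal A_s=(1-s)\mathcal A^0+s\mathcal A^\nu,$$
where $\rho$ is the radial function of $B_{i,\nu}$. The change is supported away
from $\partial B_{i,\nu}$, and where $z_i$ lies outside $T_i$ and outside the
disks $\Delta_i^0,\dots,\Delta_i^L$. Therefore it does not meet the region used
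for any other pair $(i,\nu)$, and we make all these changes at once.

For each fixed $s$, the form $\omega_s=d(\st+\mathcal A_s)$ is positive
symplectic on $D_+\times S_i$, and $\alpha_s=d\varphi+\mathcal A_s$ is a
positive contact form on $\partial D_+\times S_i$. On the blocks this follows
from Step 1, and on $Q_i$ from the convexity of the condition $d\beta>0$.
Let $\omega_B$ be the symplectic form of the ball. Then
$d\Lambda'=\omega_s+ds\wedge\partial_s\mathcal A_s+\omega_B$. The middle term
has odd degree along the ball and square zero, so it does not contribute to the
top power. Thus $d\Lambda'$ is symplectic. The same holds with $s$ replaced by
$ts$ for $0\le t\le1$, so ii) is preserved.

On $\partial D_+\times S_i\times B_{i,\nu}$ we compute
$$\Lambda'\wedge(d\Lambda')^m
=m\bigl(\alpha_s\wedge d\alpha_s
-\rho s'(\rho)\,\partial_s\alpha_s\wedge d\alpha_s\bigr)\wedge\omega_B^{m-1}.$$
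On the blocks of class $\nu$ this is positive by (\ref{slow}). On the other
blocks $\partial_s\alpha_s=0$. On $Q_i$ the form
$\partial_s\alpha_s\wedge d\alpha_s$ is a $3$-form pulled back from a surface,
so it vanishes. Hence $G$ is still a Liouville domain.

Over the product of a block of class $\nu$ with
$B^{2m-2}(R)\subset B_{i,\nu}$, the new form is $\st+R\gamma_i+\st$.
Rescaling the ball gives the required copy of $E_i$. The ball
$B^{2m}(R)\subset\prod_j\Delta_j^0$ is untouched and gives $E_0$.
\end{proof}

\begin{rem}
The order of the choices matters. A larger $R$ requires more blocks, hence more
loops, and each loop requires a thin part of its own. This does not lead to a
circle, because only the fraction $1/L$ of the blocks is inflated at any given
place, and because $\varsigma$ and $a$ do not depend on $k$.
\end{rem}

\section{Handles of index $2n-2$}
We now prove Theorem \ref{main}. By Proposition \ref{low}, we may assume that
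$W=(M\times[0,1])\cup h$, where $(M,\xi)$ is connected and $h$ has index
$2m=2n-2$.

\subsection{Models for the handle and for the surgery}\label{models}
Let $S^{2m}=S_+\cup S_-$ be the unit sphere in $\R^{2m+1}$, divided into
hemispheres. Let $S^{2m}\times D^2$ be its tubular neighborhood in
$\R^{2m+1}\times\R=\C^n$. The coordinates $(x,y)$ of $D^2$ correspond to the
outer normal and to the last factor. Identify $h$ with $S_-\times D^2$, and
$S_+\times D^2$ with $E_0\times D^2$, preserving orientations.

Since $h$ is contractible, $J|h$ is homotopic to the complex structure of
$\C^n$. On $S_+\times D^2$, the latter is homotopic to the product structure
of $E_0\times D^2$. This second homotopy is unique up to homotopy, because
$SO(2n)/U(n)$ is simply connected. Together they give a homotopy from $\xi$ to
$\ker(\lambda_{E_0}+\st)$ on the attaching region $\partial E_0\times D^2$.
Theorem \ref{CPPthm} then provides $\delta_0>0$ and a contact embedding
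$\partial E_0\times D(\delta_0)\to M$.

For $1\le i\le m$, the manifold $E_i$ is a $1$-handlebody. Fix a complex
trivialization $\tau_i$ of $T(D_+\times E_i)$ and regard it as a real framing.
Attach $2$-handles to $\{x\le0\}\times E_i$ along the core circles of
$\{0\}\times E_i$. We choose their normal framings so that $\tau_i$ extends over
the product of the trace with the $y$-axis. This is possible because
$\pi_1SO(2m-1)\to\pi_1SO(2m+2)$ is onto.

The surgery turns $E_i$ into a boundary connected sum $E_i'$ of copies of
$D^2\times S^{2m-2}$, with $\partial E_i'=\partial E_i$. The extended framing
defines an almost complex structure on $P_i=D_+\times E_i'$, which agrees with
that of $D_+\times E_i$ near $D_+\times\partial E_i$. The handles of $P_i$ have
index at most $2n-4$. So $P_i$ is a Liouville domain in this homotopy class by
Proposition \ref{low}. Theorem \ref{CPPthm} provides $\delta_i>0$ and a contact
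embedding
$$\bigl(\partial E_i\times D(\delta_i),\,\ker(\lambda_{E_i}+\st)\bigr)
\to\partial P_i.$$

\subsection{Attaching the thin handle}
Only now do we choose $R$. Take it so large that $1/R\le\delta_i$ for
$0\le i\le m$ and that Proposition \ref{thin} applies. Remove from $G$ the sets
$D_+\times\Int E$, for all the copies $E$ in Proposition \ref{thin} i).
The result is a Liouville handle $H$. Its negative boundary is the union of the
sets $D_+\times\partial E$, and each of them is contactomorphic to
$(\partial E\times D(1/R),\ker(\lambda_E+\st))$.

Take one copy of $P_i$ for each copy of $E_i$ with $i\ge1$. By Lemma
\ref{glue}, we may attach $H$ to the disjoint union of these domains and
$M\times[0,1]$, using the embeddings of \S\ref{models}. We obtain a Liouville
cobordism $W_0$ with concave end $(M,\xi)$. Let $G'$ be the manifold obtained
from $G$ by replacing each $D_+\times E_i$, $i\ge1$, with $P_i$. As an almost
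complex manifold,
$$W_0=(M\times[0,1])\cup\bigl(G'\setminus(D_+\times\Int E_0)\bigr).$$

\subsection{Embedding the result in $W$}
Take the framing of Proposition \ref{thin} ii). On a copy of $D_+\times E_i$ it
differs from $\tau_i$ by an element of $[E_i,U(n)]=H^1(E_i;\Z)$. The group
$H^1(\Pi;\Z)$ is the direct sum of these groups over all the copies.
After multiplying the framing by a map $\Pi\to U(1)$ and deforming it, we may
therefore assume that it equals $\tau_i$ on every copy.

Let $U'$ be obtained from $U$ by attaching the $2$-handles of \S\ref{models}
to all the copies of $E_i$ in $\{1\}\times\Pi'\subset\partial U$.
The framing extends to $U'\times\R$. The manifold $G'$ is a tubular neighborhood
of $F'=\partial U'$ in $U'\times\R$, where $U'$ is enlarged by an outer collar,
and its almost complex structure is the one defined by the framing.
We note two facts.
\begin{enumerate}
\item[i)] $U'$ is simply connected, since $\pi_1(U)=\prod\pi_1(S_i)$ is
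normally generated by loops in the blocks.
\item[ii)] $U'$ has dimension $2m+1$ and handles of index at most $m$, since
each $S_i$ is a $1$-handlebody and $m\ge2$.
\end{enumerate}
By ii), the framing of $U'\times\R$ is homotopic to the stabilization of a
framing of $U'$. By Hirsch's theorem \cite{Hirsch}, the latter is realized by an
immersion $U'\to\R^{2m+1}$. In general position the immersion is injective on a
spine of dimension $m$. Shrinking $U'$ towards the spine, we get an embedding.
The spine has codimension at least three, so the complement of $U'$ in
$S^{2m+1}$ is simply connected.

Make the image of $U'$ very small and place it just outside the unit ball, near
the center of $S_-$. Join it to the unit ball by a thin tube starting in $E_0$.
The union is the image of an isotopic embedding of $U'$. We may thus arrange
that $E_0=S_+$, and that the rest of $F'$ lies in the neighborhood
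$S_-\times[-1,1]$ of $S_-$ in $\R^{2m+1}$. Consequently
$G'\setminus(D_+\times\Int E_0)$ embeds in $h=S_-\times D^2$, with its almost
complex structure homotopic to that of $\C^n$. On the attaching region this
homotopy is the one used in \S\ref{models}, by the uniqueness noted there.
We conclude that $W_0$ embeds in $W$, and that its almost complex structure is
homotopic to the restriction of $J$ relative to $M\times\{0\}$.

\subsection{The complement}
Add an outer collar to $W$, and let $W'$ be the cobordism from $\partial_+W_0$
to $\partial_+W$ complementary to $W_0$. Up to homotopy, $W'$ is obtained by
gluing $h\setminus F'$ to $\partial_+W$ along $S_-\times\partial D^2$.

Write $h=S_-\times[-1,1]_x\times[-1,1]_y$. The submanifold $F'\cap h$ lies in
$\{y=0\}$ and divides it into an inner part $U_-$ and an outer part $U_+$.
The former is homotopy equivalent to $U'$, and the latter to the complement of
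$U'$ in $S^{2m+1}$. Both are simply connected. The space $h\setminus F'$ is the
union of its contractible parts $\{y\ge0\}$ and $\{y\le0\}$, which meet along
$U_+\sqcup U_-$. Therefore
$$h\setminus F'\simeq S^1\vee\Sigma U_+\vee\Sigma U_-,$$
where $\Sigma$ denotes suspension and $S^1$ is the circle $\partial D^2$.
The two suspensions are $2$-connected. So $W'$ is obtained from $\partial_+W$,
up to homotopy, by attaching cells of dimension at least three, and
$(W',\partial_+W)$ is $2$-connected.

By Theorem \ref{Wall}, $W'$ is built on $\partial_+W_0$ from handles of index at
most $2n-3$. Extend the homotopy of $J$ from $W_0$ to $W$ and apply
Proposition \ref{low} to $W'$. This extends the Liouville structure of $W_0$ to
$W$ in the homotopy class of $J$, and Theorem \ref{main} is proved. \qed

\section{Violation of the inequality and connected summands}

\subsection{Disk bundles}
In a Stein surface, an embedded closed surface $F$ of genus $g$ which is not a
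null-homologous sphere satisfies
$$[F]^2+|\langle c_1,[F]\rangle|\le 2g-2$$
(see \cite{LM}). This is the four dimensional form of the Thurston-Bennequin
inequality. The manifold $S^2\times D^2$ is not even a Liouville domain
\cite{EFill}. Nothing of this kind survives in higher dimension.

\begin{cor}
Let $F$ be a closed stably complex manifold of dimension $2n-2\ge4$. The total
space of any oriented $D^2$-bundle over $F$ admits almost complex structures,
and each of them is homotopic to the structure of a Liouville domain.
In particular $S^{2n-2}\times D^2$ is a Liouville domain.
\end{cor}

\begin{proof}
The total space has handles of index at most $2n-2$. Its tangent bundle is
stably complex and has rank $2n$, so it is complex. Apply Theorem \ref{main}.
\end{proof}

\subsection{Simply connected manifolds}
Theorems \ref{main} and \ref{Wall} immediately give the following.

\begin{cor}\label{sc}
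A compact simply connected manifold of dimension $2n\ge6$ with non-empty
connected boundary is a Liouville domain if and only if it is almost complex.
Every homotopy class of almost complex structures is realized.
\end{cor}

For example, the complement of an open ball in $\C P^n$, $n\ge3$, is a Liouville
domain. The contact structure on its boundary sphere is of course not the
standard one.

\begin{cor}\label{summand}
Let $X$ be a closed simply connected manifold of dimension $2n\ge6$. There is a
closed manifold $X'$ such that $X\#X'$ is symplectic if and only if the
complement of a point in $X$ is almost complex.
\end{cor}

\begin{proof}
The condition is clearly necessary. If it holds, the complement of an open ball
in $X$ is a Liouville domain by Corollary \ref{sc}. Every closed contact
manifold is the concave boundary of a compact symplectic manifold
(Conway-Etnyre \cite{CE}, Lazarev \cite{Lazarev}). Gluing such a cap to the
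boundary sphere gives a closed symplectic manifold of the form $X\#X'$.
\end{proof}

\begin{rem}
Eliashberg and Murphy \cite{EM} obtained symplectic forms on such connected sums
with one conical singularity, for any symplectic $X'$. In Corollary
\ref{summand} there is no singularity, but we have no control of $X'$.
The corollary is false in dimension four. By Taubes' theorem \cite{Taubes},
$K3\#K3$ is not a connected summand of any closed symplectic $4$-manifold.
\end{rem}

\subsection{Open problems}
Our method does not reach handles of index $2n-1$, since it needs a normal disk
which can be made thin.

\begin{pbm}
Does Theorem \ref{main} hold with handles of index $2n-1$ for every $n\ge3$?
\end{pbm}

An affirmative answer would give a Liouville structure on $M\times[0,1]$ for
every closed almost contact manifold $M$ of dimension at least five. Such
cylinders are the input of Mori's generalized Lutz twist \cite{Mori}.
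It would also remove the hypothesis on the fundamental group from Corollary
\ref{summand}.

\begin{pbm}
To what extent can one prescribe the contact structure on $\partial_+W$ in
Theorem \ref{main}, or the manifold $X'$ in Corollary \ref{summand}?
\end{pbm}

\end{document}
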